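# Ballistic macroscopic fluctuation theory for stochastic lattice gases, with a counterexample to the central limit theorem around the Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ballistic macroscopic fluctuation theory predicts that, on the Euler scale, the fluctuations of a many-body system are those of its initial state, carried by the Euler equations. We prove this prediction for small smooth tilts, as long as the Euler solution is smooth. The result covers locally ergodic finite-range lattice gases with product invariant measures, in any dimension and with any number of conservation laws. It gives the large deviation rate near the typical value, and Gaussian moderate deviations governed by the linearised Euler equations. In dimension one, these hold at every scale above that of the central limit theorem. Our error bound is optimal for $d\ne2$, and optimal up to a logarithm for $d=2$. In particular, we exhibit a strictly hyperbolic one-dimensional gas whose fluctuations around a smooth Euler solution are tight, but do not converge to the solution of the linearised equations.

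## 1. Introduction and notations

For diffusive particle systems, large deviations from the hydrodynamic limit were obtained by Kipnis, Olla and Varadhan [13]. They are the basis of macroscopic fluctuation theory [2]. Much less is known on the Euler scale, where space and time are rescaled by the same factor $N$. Yau's relative entropy method [24] gives the law of large numbers while the Euler solution is smooth, also for several conservation laws [15, 21]. Large deviations are understood for the one-dimensional totally asymmetric exclusion process, through the work of Jensen [11], Varadhan [22], and Quastel and Tsai [17]. These results rely on features of scalar conservation laws or on exact formulas.

Building on [6], Doyon, Perfetto, Sasamoto and Yoshimura [7, 8] proposed a general answer, called ballistic macroscopic fluctuation theory (BMFT). Consider a system in dimension $d$, started in local equilibrium with profile $u_0$. Let $\mathcal O_N(f)$ be an extensive observable of its trajectory, built from test functions $f$. The prediction is

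$$\lim_{N\to\infty}N^{-d}\log \mathbb E\,e^{\mathcal O_N(f)}=\Lambda(f):=\sup_v\big\{\mathcal V_f(v)-\mathcal I(v_0|u_0)\big\}.\tag{1.1}$$

Here $v$ ranges over solutions of the Euler equations, $\mathcal V_f(v)$ is the macroscopic value of the observable, and $\mathcal I$ is the cost of the initial profile. There is no dynamical cost. To our knowledge, (1.1) has not been derived for non-integrable interacting systems with several conservation laws.

The Gaussian version of the question is older. It asks whether fluctuations around a smooth Euler solution follow the linearised equations. Rezakhanlou [18] and Seppäläinen [19] proved this for certain totally asymmetric systems with one conservation law. Olla and Xu [16] treated an anharmonic chain in equilibrium, and listed the non-equilibrium case as an open problem. Xu [23] treated a chain out of equilibrium whose anharmonicity vanishes in the limit.

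Our first main result, Theorem 3.2, proves (1.1) for all sufficiently small smooth $f$, in the quantitative form

$$\big|\log \mathbb E\,e^{\mathcal O_N(f)}-N^d\Lambda(f)\big|\le C\|f\|\,r_N,\qquad r_N:=\begin{cases}\sqrt N,&d=1,\\ N\log N,&d=2,\\ N^{d-1},&d\ge3.\end{cases}\tag{1.2}$$

No attractiveness, convexity of the flux or strict hyperbolicity is assumed. Since the error is linear in $f$, the tilt may tend to zero with $N$. It follows that the linearised Euler equations govern density deviations of every size $a_N$ with $r_N/N^d\ll a_N\ll1$.

To prove (1.2), we linearise the Euler flow at the maximiser in (1.1). The linear term is absorbed by a change of the initial law, and the difficulty is to bound exponential moments of the remainder. We do so by differentiating an $L^p$ norm whose exponent varies in time, a device due to Gross [9]. Letting $p$ decrease produces a negative entropy term, which replaces Gronwall's lemma in Yau's method. The estimate at fixed time adapts the main lemma of Jara and Menezes [10]. Absorbing a nonlinear flux into a convex entropy has deterministic counterparts in [3, 4].

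Our second main result, Theorem 4.2, shows where the theory stops. For $d\ge3$, the order $r_N$ is attained by every model and every non-constant solution. For $d=1$, it is attained by a simple gas of dissociating particles. Thus the central limit theorem around the Euler solution, with the linearised equations as its limit, is false in general. We make no claim about large tilts, about times after a shock, or about fluctuations centred at their exact microscopic mean.

Section 2 introduces the models and proves the exponential estimate. Section 3 establishes (1.2) and its consequences, and Section 4 proves the lower bounds. A concentration lemma is deferred to the Appendix.

### 1.1. Notations

Points of $\mathbb T_N^d=(\mathbb Z/N\mathbb Z)^d$ are denoted by $x,y$, and points of $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ by $z$. The coordinate vectors are $e_1,\dots,e_d$. The shift is $(\tau_x\eta)_y=\eta_{x+y}$. A function is *local* if it depends on finitely many sites.

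We write $H(\mu|\nu)$ for relative entropy. For a probability density $h$ with respect to $\nu$, we set $\mathrm{Ent}_\nu(h)=\int h\log h\,d\nu$. The Sobolev spaces on $\mathbb T^d$ are denoted by $H^k$. Throughout, $N$ is large. The constant $C$ may change from line to line, but never depends on $N$ or on the tilt $f$.

## 2. Lattice gases, flat fields and their properties

### 2.1. The models

Let $S$ be a finite set and $\pi$ a positive probability on $S$. Let $\xi:S\to\mathbb R^n$ be such that $1,\xi^1,\dots,\xi^n$ are linearly independent, and write $\xi_x=\xi(\eta_x)$. Fix a cube $B=\{0,\dots,R\}^d$ with $R\ge1$, and rates $c:S^B\times S^B\to[0,\infty)$. A *move* is a pair $(\omega,\sigma)$ with $c(\omega,\sigma)>0$. On $S^{\mathbb T_N^d}$, define

$$Lg(\eta)=\sum_{x,\sigma}c(\eta_{x+B},\sigma)\big(g(\eta^{x,\sigma})-g(\eta)\big),$$

where $\eta^{x,\sigma}$ is obtained by writing $\sigma$ on $x+B$. Let $\Gamma(g)$ be the same sum with squared increments, and let $\mathcal E_\nu(g)=\int\Gamma(g)\,d\nu$. We study the process $\eta(t)$ with generator $NL$.

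**Definition 2.1.** These data form a *lattice gas* if the following conditions hold.

- **(A1)** Every move preserves the sum of $\xi$ over $B$. Every real function on $S$ with this property is an affine function of $\xi$.
- **(A2)** The product measure $\pi^N:=\pi^{\otimes\mathbb T_N^d}$ is invariant for all large $N$.
- **(A3)** There is a cube $B'\supset B$ such that any two elements of $S^{B'}$ with the same total $\xi$ are connected by moves and reversed moves inside $B'$.

This is essentially the setting of [21], in any dimension. In the following examples, $\pi$ is uniform.

**Example 2.2** (Exclusion processes). Take $S=\{0,1\}$ and $\xi_x=\eta_x$. Any finite-range jump law $p$ with $p(e_i)+p(-e_i)>0$ for all $i$ gives a lattice gas.

**Example 2.3** (Several species). Take $S=\{0,\dots,n\}$, and let $\xi$ list the indicators of $1,\dots,n$. Neighbours $(\alpha,\beta)$ in direction $i$ are exchanged at rate $1+b^i_\alpha-b^i_\beta\ge0$. Condition (A2) holds because the differences telescope along each line of the torus.

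**Example 2.4** (A dissociating gas). Take $d=1$ and $S=\{0,1\}^3$. The coordinates $(\mathsf a,\mathsf p,\mathsf m)$ record a molecule, a positive ion and a negative ion.

- Molecules jump one step to the right at rate one, with exclusion.
- For each type of ion, the occupations of neighbouring sites are exchanged at rate one.
- At each site, $(1,0,0)$ and $(0,1,1)$ turn into each other at rate one.

The conserved vector consists of mass and charge: $\xi=(2\mathsf a+\mathsf p+\mathsf m,\ \mathsf p-\mathsf m)$.

Each mechanism preserves the uniform measure, which gives (A2). A one-site function whose sum is preserved by the jumps is affine in $(\mathsf a,\mathsf p,\mathsf m)$, and the reaction then forces it to be affine in $\xi$. This gives (A1).

On an interval, jumps and reversed jumps rearrange each species freely. Two triples of particle numbers with the same mass and charge differ by an integer multiple of $(-1,1,1)$. Each intermediate step is achieved by a rearrangement followed by a reaction. This gives (A3).

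### 2.2. The Euler equations

Set $P(\lambda)=\log\sum_\alpha\pi(\alpha)e^{\lambda\cdot\xi(\alpha)}$. The map $\nabla P$ is a diffeomorphism from $\mathbb R^n$ onto the interior $\mathcal U$ of the convex hull of $\xi(S)$. Denote its inverse by $\lambda(u)$, and put

$$\pi_u=e^{\lambda(u)\cdot\xi-P(\lambda(u))}\pi,\qquad \chi(u)=\nabla^2P(\lambda(u)),\qquad I_0(u)=\lambda(u)\cdot u-P(\lambda(u)).$$

Expectation under the homogeneous product of $\pi_u$ is written $E_u$. For a local function $o$, we set $\tilde o(u)=E_u o$. For profiles $v,w:\mathbb T^d\to\mathcal U$, we set

$$\nu_w=\bigotimes_x\pi_{w(x/N)},\qquad \mathcal I(v|w)=\int_{\mathbb T^d}H(\pi_{v(z)}|\pi_{w(z)})\,dz.$$

The current in direction $i$ is

$$j_i(\omega)=\sum_\sigma c(\omega,\sigma)\Delta_i(\omega,\sigma),\qquad \Delta_i(\omega,\sigma)=\sum_{y\in B}y_i\big(\xi(\sigma_y)-\xi(\omega_y)\big).$$

By (A1), for $\psi\in C^2(\mathbb T^d;\mathbb R^n)$, a move or reversed move at $x$ changes $\sum_y\psi(y/N)\cdot\xi_y$ by

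$$N^{-1}\sum_i\partial_i\psi(x/N)\cdot\Delta_i+O(N^{-2}\|\psi\|_{C^2}).\tag{2.1}$$

With $J_i=\tilde j_i$ and $A_i=DJ_i$, the Euler equations are

$$\partial_tw+\sum_i\partial_iJ_i(w)=0.\tag{2.2}$$

Define $j_i^*$ like $j_i$, using the reversed rates $c^*(\omega,\sigma)=c(\sigma,\omega)\pi^{\otimes B}(\sigma)/\pi^{\otimes B}(\omega)$. Exchanging $\omega$ and $\sigma$ shows that $E_uj_i^*=-J_i(u)$.

**Definition 2.5** (Flat fields). Fix a finite box $Q$. A *field* is a function $F:\mathbb T^d\times S^Q\to\mathbb R$ that is Lipschitz in its first variable. Its norm $\|F\|$ is its supremum norm plus its largest Lipschitz constant. We write

$$\langle F\rangle(\eta)=\sum_xF(x/N,\tau_x\eta).$$

The field is *flat along a profile* $w$ if, for every $z$, the function $v\mapsto E_vF(z,\cdot)$ and its differential vanish at $v=w(z)$.

For any local function $o$, the field

$$[o]_w:=o-\tilde o(w)-D\tilde o(w)(\xi_0-w)$$

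is flat along $w$. The next lemma is the usual starting point of the relative entropy method. Its first part is the Onsager relation of [21].

**Lemma 2.6.**

(i) For every $C^2$ profile $w$, one has $\sum_i\int\partial_i\lambda(w)\cdot J_i(w)\,dz=0$. The matrices $A_i\chi$ are symmetric.

(ii) Let $w$ be a $C^1$ solution of (2.2) on $[0,T]$, with $\sup_s\|w_s\|_{C^2}<\infty$. Let $L_s^*$ be the adjoint of $L$ in $L^2(\nu_{w_s})$. Then, uniformly in $s$ and in the configuration,

$$\mathcal R_s:=NL_s^*1-\partial_s\log\nu_{w_s}=\Big\langle\sum_i\partial_i\lambda(w_s)\cdot[j_i^*]_{w_s}\Big\rangle+O(N^{d-1}).$$

*Proof.* By (A2), the total jump rates for $c$ and $c^*$ agree in every configuration. Hence, for the adjoint in $L^2(\nu_w)$,

$$L^*1(\eta)=\sum_{x,\sigma}c^*(\eta_{x+B},\sigma)\Big(\frac{e(\eta^{x,\sigma})}{e(\eta)}-1\Big),\qquad e=\frac{d\nu_w}{d\pi^N}.$$

By (2.1),

$$NL^*1=\Big\langle\sum_i\partial_i\lambda(w)\cdot j_i^*\Big\rangle+O(N^{d-1}).$$

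The left side has mean zero under $\nu_w$. Dividing by $N^d$ and letting $N\to\infty$ gives the identity in (i). Profiles depending only on $z_i$ show that $J_i\cdot d\lambda$ is an exact form. Thus $\partial J_i/\partial\lambda=A_i\chi$ is symmetric.

This symmetry turns (2.2) into $\partial_s\lambda=-\sum_iA_i^{\mathsf T}\partial_i\lambda$. Moreover,

$$\partial_s\log\nu_{w_s}=\langle\partial_s\lambda\cdot(\xi_0-w_s)\rangle,$$

and (i) gives $\langle\sum_i\partial_i\lambda\cdot J_i(w_s)\rangle=O(N^{d-1})$. Combining these formulas proves (ii). ∎

### 2.3. Exponential moments of flat fields

In this subsection, profiles take values in a fixed compact set $\mathcal K\subset\mathcal U$. Constants depend only on the model, $Q$, $\mathcal K$, $T$ and the bound $M$ in the statements.

**Lemma 2.7.** Let $w$ be $M$-Lipschitz, and let $F$ be flat along $w$ with $\|F\|\le M$. For every probability density $h$ with respect to $\nu=\nu_w$,

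$$\int\langle F\rangle h\,d\nu\le N\mathcal E_\nu(\sqrt h)+C\big(\mathrm{Ent}_\nu(h)+r_N\big).$$

*Proof.* Errors of order $N^{d-1}$ are harmless, since $N^{d-1}\le r_N$. In particular, we may translate any term of $F$ by a fixed lattice vector.

**First step: integration by parts.** Let $\mathsf T$ be an involution of $S^{B'}$ preserving the total $\xi$, and let $\mathsf T_x$ denote its action on $x+B'$. The exchange of two neighbouring sites is an example. Changing a bounded number of sites changes $\nu$ by a bounded factor. Therefore (A3) and the Cauchy–Schwarz inequality give

$$\sum_x\int(\varphi\circ\mathsf T_x-\varphi)^2d\nu\le C\mathcal E_\nu(\varphi).\tag{2.3}$$

Call $V_x$ *odd* if the function $\eta\mapsto V_x(\eta)\pi^N(\eta)$ changes sign under $\mathsf T_x$. With $e=d\nu/d\pi^N$, we then have

$$\int V_xh\,d\nu=\frac12\int V_x\Big(h-(h\circ\mathsf T_x)\frac{e\circ\mathsf T_x}{e}\Big)d\nu.$$

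Here $e\circ\mathsf T_x/e=1+O(1/N)$ and $|V_x\circ\mathsf T_x|\le C|V_x|$. Factor $h-h\circ\mathsf T_x$ as a difference of squares, and apply Young's inequality and (2.3). For every $\delta>0$, this yields

$$\int\sum_xV_x\,h\,d\nu\le\delta N\mathcal E_\nu(\sqrt h)+\frac{C_\delta}N\int\sum_x(V_x^2+1)h\,d\nu.\tag{2.4}$$

We use (2.4) a bounded number of times, with the values of $\delta$ adding up to at most one.

**Second step: removal of the one-site part.** Fix $z$ and put $u=w(z)$. Choose $\alpha_0\in S$. Expand $F(z,\cdot)$ in products, over distinct sites $y$, of the variables

$$\mathbf 1_{\{\eta_y=\alpha\}}-\pi_u(\alpha),\qquad \alpha\ne\alpha_0.$$

The coefficients are Lipschitz in $z$, and the constant term vanishes. After translation to the origin, the terms of degree one add up to the one-site function

$$\mathsf PF:=\sum_yE_u[F\mid\eta_y=\cdot\,].$$

By flatness, $\mathsf PF$ belongs to the orthogonal complement $\mathcal N_u$ of $1,\xi^1,\dots,\xi^n$ in $L^2(\pi_u)$.

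Let $\Pi$ be conditional expectation on $S^{B'}$ given the total $\xi$. It does not depend on $u$. For $b\in\mathcal N_u$, set

$$\Sigma b=\sum_{y\in B'}b(\eta_y),\qquad \mathsf Db=\Sigma b-\Pi\Sigma b.$$

Since $E_v\mathsf Db=0$ for all $v$, the map $\mathsf P\mathsf D$ sends $\mathcal N_u$ to itself. Also

$$E_u[b\,\mathsf P\mathsf Db]=E_u[(\mathsf Db)^2].$$

If this vanishes, then $\Sigma b$ is a function of the total $\xi$, so it is preserved by all moves. By (A1), $b=0$. Thus $\mathsf P\mathsf D$ is invertible on $\mathcal N_u$, with inverse smooth in $u$.

Choose $b=(\mathsf P\mathsf D)^{-1}\mathsf PF$, which is Lipschitz in $z$. Up to $O(N^{d-1})$, the sum $\langle F-\mathsf Db\rangle$ contains only products of degree at least two.

It remains to bound $\langle\mathsf Db\rangle$. On a class $\mathcal C\subset S^{B'}$ with given total $\xi$,

$$\mathsf Db(\omega)=\sum_{\omega'\in\mathcal C}\frac{\pi^{\otimes B'}(\omega')}{\pi^{\otimes B'}(\mathcal C)}\big(\Sigma b(\omega)-\Sigma b(\omega')\big).$$

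Each pair $\{\omega,\omega'\}$ contributes a bounded function that is odd for the involution interchanging $\omega$ and $\omega'$. So (2.4) applies, with last term $O(N^{d-1})$.

**Third step: products of degree at least two.** Here we follow [10]. Translate the product so that its lexicographically largest site is the origin, and centre each factor under $\nu$. Both operations cost $O(N^{d-1})$. Its contribution becomes

$$\sum_xG_x\bar\theta_x,\qquad \theta_x=\mathbf 1_{\{\eta_x=\alpha\}},\qquad \bar\theta_x=\theta_x-\nu(\theta_x).$$

The variables $G_x$ are bounded, centred and of fixed range. They do not depend on sites in $x+\{0,1,2,\dots\}^d$.

Let $m_\ell$ be the uniform probability on $\{0,\dots,\ell-1\}^d$. Let $g(\ell)$ equal $\ell$, $\log\ell$ or $1$ for $d=1$, $d=2$ or $d\ge3$ respectively. The flow lemma of [10, Section 3] provides functions $\phi_i$, supported in $\{0,\dots,2\ell-2\}^d$, such that $\sum_{i,y}\phi_i(y)^2\le Cg(\ell)$ and

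$$a(0)-\sum_y(m_\ell*m_\ell)(y)a(y)=\sum_{i,y}\phi_i(y)\big(a(y)-a(y+e_i)\big)$$

for every function $a$. Consequently,

$$\sum_xG_x\bar\theta_x=\sum_xG_x^\ell\bar\theta_x^\ell+\sum_{x,i}W_{x,i}(\bar\theta_x-\bar\theta_{x+e_i}),$$

where

$$G_x^\ell=\sum_ym_\ell(y)G_{x-y},\qquad \bar\theta_x^\ell=\sum_ym_\ell(y)\bar\theta_{x+y},\qquad W_{x,i}=\sum_y\phi_i(y)G_{x-y}.$$

The variable $W_{x,i}$ depends on neither $\eta_x$ nor $\eta_{x+e_i}$. Hence $W_{x,i}(\theta_x-\theta_{x+e_i})$ is odd for their exchange. Replacing $\bar\theta$ by $\theta$ in this term costs at most $C(W_{x,i}^2+1)/N$. By (2.4) and Lemma 5.1,

$$\int\sum_xG_x\bar\theta_x\,h\,d\nu\le\delta N\mathcal E_\nu(\sqrt h)+C_\delta\Big(1+\frac{\ell^dg(\ell)}N\Big)\Big(\mathrm{Ent}_\nu(h)+\frac{N^d}{\ell^d}\Big)+C_\delta N^{d-1}.$$

Choose $\ell$ with $\ell^dg(\ell)$ of order $N$. Then $N^d/\ell^d$ is of order $r_N$, which completes the proof. ∎

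The following exponential form of the Boltzmann–Gibbs principle is our main tool.

**Theorem 2.8.** Let $w$ be a $C^1$ solution of (2.2) on $[0,T]$ with $\sup_s\|w_s\|_{C^2}\le M$. Let $F_s$ be flat along $w_s$ and piecewise continuous in $s$, with $\|F_s\|\le M$. There are $\varepsilon_0>0$ and $C<\infty$ such that the process started from $\nu_{w_0}$ satisfies

$$\log\mathbb E\exp\Big(\varepsilon\int_0^T\langle F_s\rangle(\eta(s))\,ds\Big)\le C|\varepsilon|\,r_N\qquad\text{for all }|\varepsilon|\le\varepsilon_0.$$

*Proof.* By Jensen's inequality and the symmetry $F\mapsto-F$, it suffices to treat $\varepsilon=\varepsilon_0$. Put $V_s=\varepsilon_0\langle F_s\rangle$ and $\nu_s=\nu_{w_s}$. Define the positive function $g_s$ by

$$g_s(\eta)\nu_s(\eta)=\mathbb E\big[e^{\int_0^sV_t(\eta(t))dt};\ \eta(s)=\eta\big].$$

For fixed $p\in(1,2]$, the forward equation gives

$$\partial_s\int g_s^p\,d\nu_s=pN\int g_sLg_s^{p-1}d\nu_s+\int\big(pV_s-(p-1)\partial_s\log\nu_s\big)g_s^p\,d\nu_s.$$

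For $a,b\ge0$, the weighted arithmetic–geometric mean inequality gives

$$pab^{p-1}\le(2-p)a^p+2(p-1)(ab)^{p/2}.$$

Equivalently,

$$pa(b^{p-1}-a^{p-1})\le(p-1)\big[b^p-a^p-(b^{p/2}-a^{p/2})^2\big].$$

Therefore $p\,gLg^{p-1}\le(p-1)[Lg^p-\Gamma(g^{p/2})]$.

Now let $p$ depend on $s$. Set $\vartheta=1-1/p$ and $h_s=g_s^p/\int g_s^p\,d\nu_s$. The derivative of $\log\|g\|_p$ in $p$ is $p^{-2}\mathrm{Ent}(h)$, so

$$\frac d{ds}\log\|g_s\|_{L^{p(s)}(\nu_s)}\le\vartheta'\,\mathrm{Ent}_{\nu_s}(h_s)+\vartheta\Big[\int\Big(\mathcal R_s+\frac{V_s}\vartheta\Big)h_s\,d\nu_s-N\mathcal E_{\nu_s}(\sqrt{h_s})\Big].$$

Suppose that $\varepsilon_0\le\vartheta$. By Lemma 2.6, $\mathcal R_s+V_s/\vartheta$ equals $\langle F'\rangle+O(N^{d-1})$, for a flat field $F'$ whose norm is bounded independently of $\varepsilon_0$ and $\vartheta$. Lemma 2.7 then bounds the bracket by $C_1(\mathrm{Ent}_{\nu_s}(h_s)+r_N)$, with $C_1$ independent of these two parameters.

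Choose

$$\vartheta(s)=\tfrac12e^{-C_1s},\qquad\varepsilon_0=\vartheta(T).$$

The entropy terms cancel. Since $g_0=1$, we obtain $\log\|g_T\|_1\le\log\|g_T\|_{p(T)}\le C_1Tr_N$. ∎

## 3. Ballistic macroscopic fluctuation theory

Fix a $C^\infty$ solution $u:[0,T]\times\mathbb T^d\to\mathcal U$ of (2.2). From now on, $\mathbb E$ refers to the process started from $\nu_{u_0}$.

Fix times $0\le t_1<\dots<t_K\le T$, an integer $k>d/2+2$, and a vector-valued local function $o$, for example the currents. A *tilt* is a family $f=(f_0,f_1,\dots,f_K)$ with $f_0\in C([0,T];H^k)$ and $f_1,\dots,f_K\in H^k$. Its norm is

$$\|f\|=\sup_s\|f_0(s)\|_{H^k}+\sum_{l=1}^K\|f_l\|_{H^k}.$$

The microscopic observable and its macroscopic value are

$$\mathcal O_N(f)=\sum_{l=1}^K\sum_xf_l(x/N)\cdot\xi_x(t_l)+\int_0^T\sum_xf_0(s,x/N)\cdot o(\tau_x\eta(s))\,ds,$$

$$\mathcal V_f(v)=\sum_{l=1}^K\int f_l\cdot v_{t_l}\,dz+\int_0^T\!\!\int f_0\cdot\tilde o(v)\,dz\,ds.$$

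In the definition (1.1) of $\Lambda(f)$, the supremum is over all $C^1$ solutions $v:[0,T]\times\mathbb T^d\to\mathcal U$ of (2.2).

As a function of the initial profile, $\mathcal V_f$ is nonlinear. Its derivative at a solution $w$ is $\psi_{0-}$, where $\psi$ solves the backward system

$$\partial_s\psi+\sum_iA_i(w)^{\mathsf T}\partial_i\psi=-D\tilde o(w)^{\mathsf T}f_0,\qquad\psi_{t_l-}-\psi_{t_l+}=f_l,\qquad\psi_{T+}=0.\tag{3.1}$$

By Lemma 2.6, (2.2) and (3.1) are symmetrised by $\chi^{-1}$ and $\chi$ respectively. We use the following standard consequences of the theory of symmetric hyperbolic systems [12, 14]. There are $\delta_0>0$, a compact set $\mathcal K\subset\mathcal U$ and $C<\infty$ such that, whenever $\|\phi\|_{H^k}\le\delta_0$:

- **(E1)** Equation (2.2) with $\lambda(w_0)=\lambda(u_0)+\phi$ has a unique solution $w\in C([0,T];H^k)\cap C^1([0,T];H^{k-1})$. It takes values in $\mathcal K$, and $\sup_s\|w_s\|_{H^k}\le C$.
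- **(E2)** Along this solution, the linear system $\partial_s\psi+\sum_iA_i(w)^{\mathsf T}\partial_i\psi=b$ is well posed in $H^m$ for $m=0$ and $m=k$. For all $s,t\in[0,T]$,
$$\|\psi_s\|_{H^m}\le C\big(\|\psi_t\|_{H^m}+\sup_{[0,T]}\|b\|_{H^m}\big).$$

In particular, the solution of (3.1) is bounded by $C\|f\|$ in $H^k$, and hence in $C^2$. Let $\psi^f$ denote $\psi_{0-}$ when $w=u$, and set

$$\sigma^2(f)=\int\psi^f\cdot\chi(u_0)\psi^f\,dz.\tag{3.2}$$

This is the variance obtained by transporting the initial white noise with the linearised Euler equations.

**Proposition 3.1.** For $\|f\|$ small enough, there is a unique $\phi$ with $\|\phi\|_{H^k}\le\delta_0$ such that the solutions in (E1) and (3.1) satisfy

$$\lambda(w_0)-\lambda(u_0)=\psi_{0-}.\tag{3.3}$$

This solution $w=w^f$ attains the supremum in (1.1). It depends continuously on $f$ in $C([0,T];L^2)$, and

$$\Lambda(f)=\mathcal V_f(u)+\tfrac12\sigma^2(f)+O(\|f\|^3).\tag{3.4}$$

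*Proof.* Let $w$ be as in (E1), and let $v$ be any $C^1$ solution. Lemma 2.6(i) shows that $\int I_0(v_s)\,dz$ is constant. It also gives the relative entropy identity of [4]:

$$\frac d{ds}\mathcal I(v_s|w_s)=-\sum_i\int\partial_i\lambda(w)\cdot\big(J_i(v)-J_i(w)-A_i(w)(v-w)\big)dz.$$

The functions $J_i$ and $\tilde o$ are smooth and bounded on $\mathcal U$. Their first-order Taylor remainders at $w\in\mathcal K$ are therefore at most $C|v-w|^2$, for all $v\in\mathcal U$. Pinsker's inequality and Gronwall's lemma yield

$$\sup_s\|v_s-w_s\|_{L^2}^2\le C\mathcal I(v_0|w_0).\tag{3.5}$$

Differentiating $\int\psi\cdot(v-w)\,dz$ in time and using (3.1) leaves only these Taylor remainders, multiplied by $\partial_i\psi$ and $f_0$. Thus

$$\Big|\mathcal V_f(v)-\mathcal V_f(w)-\int\psi_{0-}\cdot(v_0-w_0)\,dz\Big|\le C\|f\|\,\mathcal I(v_0|w_0).\tag{3.6}$$

Consider the map $\Xi_f:\phi\mapsto\psi_{0-}$ on the closed $H^k$ ball of radius $\delta_0$. This ball is complete for the $L^2$ distance. By (E2) and (3.5),

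$$\|\Xi_f\phi\|_{H^k}\le C\|f\|,\qquad\|\Xi_f\phi-\Xi_f\phi'\|_{L^2}\le C\|f\|\,\|\phi-\phi'\|_{L^2}.$$

For the second bound, note that the difference of the two backward solutions has no jumps, and its source is bounded by $C\|f\||w-w'|$. Hence $\Xi_f$ has a unique fixed point for small $f$. Since $\Xi_f$ is linear in $f$, the fixed point is continuous in $f$ for the $L^2$ norm. The continuity of $w^f$ follows from (3.5).

Under (3.3), we have

$$\mathcal I(v_0|u_0)=\mathcal I(w_0|u_0)+\int\psi_{0-}\cdot(v_0-w_0)\,dz+\mathcal I(v_0|w_0).$$

Together with (3.6), this shows that $w^f$ is a maximiser as soon as $C\|f\|\le1$.

Finally, the fixed point satisfies $\|\phi\|_\infty\le C\|f\|$ and $\|\phi-\psi^f\|_{L^2}\le C\|f\|^2$. Also $w_0-u_0=\chi(u_0)\phi+O(|\phi|^2)$. Applying (3.6) around $u$, and expanding the entropy, we get

$$\mathcal V_f(w^f)=\mathcal V_f(u)+\sigma^2(f)+O(\|f\|^3),\qquad\mathcal I(w^f_0|u_0)=\tfrac12\sigma^2(f)+O(\|f\|^3).$$

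This proves (3.4). ∎

Equations (2.2), (3.1) and (3.3) are the saddle point equations of BMFT.

**Theorem 3.2.** For every lattice gas and every smooth solution $u$ on $[0,T]$, there are $\delta>0$ and $C<\infty$ such that, for all large $N$ and all tilts with $\|f\|\le\delta$,

$$\big|\log\mathbb E\,e^{\mathcal O_N(f)}-N^d\Lambda(f)\big|\le C\|f\|\,r_N.$$

**Remark 3.3.** Only the tilt is small. The solution $u$ may be far from equilibrium, and $T$ may be any time up to which it is smooth.

*Proof of Theorem 3.2.* We may assume that $f\neq0$. Let $w=w^f$, and let $\psi$ solve (3.1). Write $\mathbb E'$ for expectation when the process starts from $\nu_{w_0}$.

**First step: change of the initial law.** Set

$$\mathcal Y_s=\sum_x\psi_s(x/N)\cdot\big(\xi_x(s)-w_s(x/N)\big).$$

By (3.3) and a Riemann sum estimate,

$$\log\frac{d\nu_{w_0}}{d\nu_{u_0}}=\mathcal Y_{0-}+N^d\mathcal I(w_0|u_0)+O(\|f\|N^{d-1}).$$

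Since $w$ attains the supremum in (1.1), it follows that

$$\log\mathbb E\,e^{\mathcal O_N(f)}=N^d\Lambda(f)+\log\mathbb E'e^X+O(\|f\|N^{d-1}),\tag{3.7}$$

where $X=\mathcal O_N(f)-N^d\mathcal V_f(w)-\mathcal Y_{0-}$.

**Second step: decomposition of the remainder.** By (2.1), (2.2) and (3.1), the drift of $\mathcal Y_s$ between the times $t_l$ is

$$\Big\langle\sum_i\partial_i\psi_s\cdot[j_i]_{w_s}-f_0(s)\cdot D\tilde o(w_s)(\xi_0-w_s)\Big\rangle+O(\|f\|N^{d-1}).$$

At time $t_l$, the process $\mathcal Y$ decreases by $\langle f_l\cdot(\xi_0-w_{t_l})\rangle$. Since $\mathcal Y_{T+}=0$, Dynkin's formula gives

$$X=\mathcal Z+\mathcal M_T+O(\|f\|N^{d-1}),\qquad \mathcal Z=\int_0^T\langle F_s\rangle(\eta(s))\,ds.$$

Here $\mathcal M$ is the compensated sum of the jumps of $\mathcal Y$ caused by moves, and

$$F_s=f_0(s)\cdot[o]_{w_s}+\sum_i\partial_i\psi_s\cdot[j_i]_{w_s}.$$

The field $F_s$ is flat along $w_s$, and $\|F_s\|\le C\|f\|$.

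**Third step: exponential estimates.** The jumps of $\mathcal M$ are at most $C\|f\|/N$, and their total rate is at most $CN^{d+1}$. The exponential martingale therefore gives

$$\log\mathbb E'e^{2\mathcal M_T}\le C\|f\|^2N^{d-1}.$$

Apply Theorem 2.8 to $F/\|f\|$. By (E1), its constants are uniform in $f$. When $2\|f\|\le\varepsilon_0$, we obtain

$$\log\mathbb E'e^{\pm2\mathcal Z}\le C\|f\|r_N.$$

The Cauchy–Schwarz inequality now gives $\log\mathbb E'e^X\le C\|f\|r_N$. By Jensen's inequality,

$$\log\mathbb E'e^X\ge\mathbb E'\mathcal Z-C\|f\|N^{d-1},\qquad\mathbb E'\mathcal Z\ge-\tfrac12\log\mathbb E'e^{-2\mathcal Z}\ge-C\|f\|r_N.$$

Inserting these bounds in (3.7) concludes the proof. ∎

In the next two corollaries, $f$ is a fixed tilt of any size with $\sigma^2(f)>0$. We write

$$D_N=N^{-d}\mathcal O_N(f)-\mathcal V_f(u).$$

**Corollary 3.4** (Large deviations near the typical value). There is $y_0>0$ such that, for $0<y<y_0$,

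$$\lim_{N\to\infty}N^{-d}\log\mathbb P(D_N\ge y)=-\min\big\{\mathcal I(v_0|u_0):\ \mathcal V_f(v)\ge\mathcal V_f(u)+y\big\},$$

where $v$ ranges over the $C^1$ solutions of (2.2).

*Proof.* Near zero, the function $\theta\mapsto\Lambda(\theta f)$ is convex and has the continuous subgradient $\mathcal V_f(w^{\theta f})$. It is therefore $C^1$. By (3.4), every small $y>0$ equals $\mathcal V_f(w^{\theta f})-\mathcal V_f(u)$ for some $\theta>0$ to which Theorem 3.2 applies. By maximality, $w^{\theta f}$ attains the minimum in the statement. That minimum is the Legendre transform at $y$ of $\theta\mapsto\Lambda(\theta f)-\theta\mathcal V_f(u)$.

The exponential Chebyshev inequality gives the upper bound. By differentiability, $D_N$ converges in probability to $y$ under the law tilted by $e^{\theta\mathcal O_N(f)}$. This gives the lower bound for every neighbourhood of $y$, as in [5, Section 2.3]. Apply it at $y'>y$ and let $y'\downarrow y$, using the continuity of the Legendre transform. ∎

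**Corollary 3.5** (Moderate deviations). Let $a_N\to0$ with $a_NN^d/r_N\to\infty$. For every $y>0$,

$$\lim_{N\to\infty}\frac1{a_N^2N^d}\log\mathbb P(D_N\ge a_Ny)=-\frac{y^2}{2\sigma^2(f)}.$$

*Proof.* Theorem 3.2 and (3.4) give, for every fixed $\theta\in\mathbb R$,

$$\log\mathbb E\,e^{\theta a_NN^dD_N}=\tfrac12\theta^2\sigma^2(f)a_N^2N^d+O(a_N^3N^d+a_Nr_N).\tag{3.8}$$

The error is $o(a_N^2N^d)$. Also $a_N^2N^d\to\infty$, because $r_N\ge N^{d/2}$. The Gärtner–Ellis theorem [5, Theorem 2.3.6] applies. ∎

The condition on $a_N$ reads $a_N\gg N^{-1/2}$ for $d=1$, $a_N\gg(\log N)/N$ for $d=2$, and $a_N\gg1/N$ for $d\ge3$.

## 4. The limit of the theory: failure of the central limit theorem

Apply Theorem 3.2 to $\theta f$, divide by $\theta$ and let $\theta\to0$. This gives

$$\big|\mathbb E\,\mathcal O_N(f)-N^d\mathcal V_f(u)\big|\le C\|f\|r_N.\tag{4.1}$$

A smaller error scale in Theorem 3.2 would improve (4.1) accordingly. To test optimality, it is thus enough to bound one bias from below. We choose

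$$b_N(t)=-\sum_x\lambda(u_t(x/N))\cdot\big(\mathbb E\,\xi_x(t)-u_t(x/N)\big).$$

Let $\mu_t$ be the law of $\eta(t)$. We shall use that $\sum_xa(x/N)=N^d\int a\,dz+O(1)$ for every $a\in C^\infty(\mathbb T^d)$.

**Lemma 4.1.** For $t\in[0,T]$,

$$b_N(t)=H(\mu_t|\nu_{u_t})+\big[H(\mu_0|\pi^N)-H(\mu_t|\pi^N)\big]+O(1).$$

The first two terms on the right are non-negative.

*Proof.* The definition of $\nu_{u_t}$ gives

$$H(\mu_t|\nu_{u_t})=H(\mu_t|\pi^N)+b_N(t)-\sum_xI_0(u_t(x/N)).$$

Since $\int I_0(u_t)\,dz$ is conserved, the last sum equals $H(\mu_0|\pi^N)+O(1)$. Relative entropy with respect to an invariant measure does not increase. ∎

For $d=1$, define the fluctuation field around the Euler solution by

$$Y_t^N(\phi)=N^{-1/2}\sum_x\phi(x/N)\cdot\big(\xi_x(t)-u_t(x/N)\big).$$

The linearised Euler equations predict a centred Gaussian limit, with variance given by (3.2).

**Theorem 4.2.**

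(i) For every lattice gas, every smooth solution with non-constant $u_0$, and every $t\in(0,T]$,

$$\liminf_{N\to\infty}N^{1-d}\,b_N(t)>0.$$

(ii) Consider the gas of Example 2.4, with zero initial charge and a smooth non-constant initial mass profile $\rho_0:\mathbb T\to(0,2)$. The Euler system is strictly hyperbolic along the solution. For all small $t>0$, the variables $Y_t^N(\lambda(u_t))$ have bounded exponential moments of every order, and

$$\limsup_{N\to\infty}\mathbb E\,Y_t^N(\lambda(u_t))<0.$$

In particular, their laws are tight and no limit point is centred.

*Proof.* **First step: dissipation of entropy.** Let $h_s=d\mu_s/d\pi^N$. The inequality $a\log(b/a)\le2\sqrt a(\sqrt b-\sqrt a)$ and (A2) give

$$H(\mu_0|\pi^N)-H(\mu_t|\pi^N)\ge N\int_0^t\mathcal E_{\pi^N}(\sqrt{h_s})\,ds.$$

Choose $i$ with $\partial_iu_0\not\equiv0$. Each $\xi_{x+e_i}-\xi_x$ is odd for the exchange of these two sites. By (2.3) and the Cauchy–Schwarz inequality,

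$$\sum_x\partial_iu_s(x/N)\cdot\mathbb E\big[\xi_{x+e_i}(s)-\xi_x(s)\big]\le CN^{d/2}\mathcal E_{\pi^N}(\sqrt{h_s})^{1/2}.$$

Summation by parts and (4.1) show that the left side is $N^{d-1}(\|\partial_iu_s\|_{L^2}^2+o(1))$. Hence

$$\liminf_{N\to\infty}N^{2-d}\mathcal E_{\pi^N}(\sqrt{h_s})\ge C^{-1}\|\partial_iu_s\|_{L^2}^4.$$

Fatou's lemma and Lemma 4.1 prove (i).

**Second step: the Euler solution for the dissociating gas.** At zero charge, $\lambda=(\lambda_1,0)$. The three occupation variables are independent. The densities of molecules and of each type of ion are

$$\alpha=\frac{e^{2\lambda_1}}{1+e^{2\lambda_1}},\qquad\beta=\frac{e^{\lambda_1}}{1+e^{\lambda_1}}.$$

The mass is $\rho=2\alpha+2\beta$ and its flux is $2\alpha(1-\alpha)$. The charge flux vanishes identically.

For $\rho\in(0,2)$, both $\alpha$ and $\beta$ are below $1/2$. The mass flux therefore has a positive derivative in $\rho$. This derivative and zero are the two characteristic speeds, so the system is strictly hyperbolic there. The variance $\kappa(\rho)=2\beta(1-\beta)$ of the charge $q_x=\mathsf p_x-\mathsf m_x$ is also strictly increasing on $(0,2)$.

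The solution is $u_t=(\rho_t,0)$, and $\rho$ is constant along characteristics. Since $\partial_t\rho\not\equiv0$ at time zero, $\rho_t\not\equiv\rho_0$ for all small $t>0$. Fix such a $t$. There are an interval $\mathcal J\subset\mathbb T$ and $c_0>0$ such that

$$\big|e^{-\kappa(\rho_t(z))/2}-e^{-\kappa(\rho_0(z))/2}\big|\ge3c_0\qquad(z\in\mathcal J).\tag{4.2}$$

**Third step: long charge waves are frozen.** Let $M$ be a large constant and $m=\lceil M\sqrt N\rceil$. Fix $\gamma\in C_c^\infty(0,1)$ with $\int\gamma^2=1$. For a block $(x_0,x_0+m]\subset N\mathcal J$, put

$$\gamma_m(x)=m^{-1/2}\gamma\big((x-x_0)/m\big),\qquad Z=\sum_x\gamma_m(x)q_x.$$

Reactions leave $q_x$ unchanged. Thus $Lq_x=\Delta q_x$, where $\Delta$ is the discrete Laplacian, and

$$\mathcal M_s=\sum_x\big(e^{N(t-s)\Delta}\gamma_m\big)(x)\,q_x(s)$$

is a martingale with $\mathcal M_t=Z(t)$. The heat semigroup contracts the $\ell^2$ norm of the discrete gradient, so

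$$\mathbb E(\mathcal M_t-\mathcal M_0)^2\le2Nt\|\nabla\gamma_m\|_2^2.$$

The initial charges are independent, centred and bounded by one. Therefore

$$\mathbb E(\mathcal M_0-Z(0))^2\le\|e^{Nt\Delta}\gamma_m-\gamma_m\|_2^2\le Nt\|\nabla\gamma_m\|_2^2.$$

As $\|\nabla\gamma_m\|_2^2\le C/m^2$, we obtain $\mathbb E|Z(t)-Z(0)|\le C/M$. Choose $M$ so that this is at most $c_0$.

**Fourth step: the entropy lower bound.** By independence, uniformly over the blocks and for $s\in\{0,t\}$,

$$\int\cos Z\,d\nu_{u_s}=e^{-\kappa(\rho_s(x_0/N))/2}+o(1).$$

Together with (4.2) and the third step, this gives, for large $N$,

$$\Big|\int\cos Z\,d\mu_t-\int\cos Z\,d\nu_{u_t}\Big|\ge c_0.$$

By Pinsker's inequality, the marginals of $\mu_t$ and $\nu_{u_t}$ on the block have relative entropy at least $c_0^2/2$. The interval $N\mathcal J$ contains at least $c_1\sqrt N$ disjoint blocks, for some $c_1>0$. Relative entropy with respect to a product measure is superadditive over disjoint blocks. Hence

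$$H(\mu_t|\nu_{u_t})\ge\tfrac12c_0^2c_1\sqrt N.$$

Lemma 4.1 now yields

$$\mathbb E\,Y_t^N(\lambda(u_t))=-N^{-1/2}b_N(t)\le-\tfrac12c_0^2c_1+o(1).$$

Finally, (3.8) remains valid for $a_N=N^{-1/2}$. It shows that $\sup_N\mathbb E\,e^{\theta Y_t^N(\phi)}<\infty$ for every real $\theta$ and every smooth $\phi$. The variables are thus tight and uniformly integrable, so every limit point has a negative mean. ∎

**Remark 4.3.** Theorem 4.2 shows that $r_N$ cannot be replaced by $o(r_N)$ in Theorem 3.2 when $d=1$ or $d\ge3$. For $d=2$, at most the logarithm could be removed.

The mechanism in part (ii) is a current that depends quadratically on a diffusive conserved quantity. This coupling is familiar from nonlinear fluctuating hydrodynamics [20]. It is also responsible for the superdiffusion of energy in noisy harmonic chains [1].

## 5. Appendix

The following concentration estimate is of the kind used in [10].

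**Lemma 5.1.** Let $\nu$ be a product measure. Let $(G_x)$ be centred, uniformly bounded variables, with $G_x$ depending only on sites within a fixed distance of $x$. Let $a$ be supported in $[-2\ell,2\ell]^d$, where $1\le\ell=o(N)$, and set $X_x=\sum_ya(y)G_{x+y}$. Then, for every probability density $h$,

$$\int\sum_xX_x^2\,h\,d\nu\le C\|a\|_2^2\big(\ell^d\,\mathrm{Ent}_\nu(h)+N^d\big).$$

*Proof.* Split the sum defining $X_x$ into a bounded number of sums of independent variables. Hölder's inequality and Hoeffding's lemma give

$$\int e^{\theta X_x}d\nu\le e^{\theta^2v/2},\qquad v=C\|a\|_2^2.$$

Integrating this against a Gaussian law in $\theta$ gives $\int e^{X_x^2/(4v)}d\nu\le\sqrt2$.

Partition the torus into $K'\le C\ell^d$ classes such that the variables $X_x$ within each class are independent. A second application of Hölder's inequality gives

$$\log\int\exp\Big(\frac1{4vK'}\sum_xX_x^2\Big)d\nu\le\frac{N^d}{K'}\log\sqrt2.$$

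The claim follows from the entropy inequality $\int Vh\,d\nu\le\mathrm{Ent}_\nu(h)+\log\int e^Vd\nu$. ∎
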